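\documentclass{article}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Nu}{\mathit{Nu}}
\newcommand{\Ra}{\mathit{Ra}}
\newcommand{\Pra}{\mathit{Pr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\title{The sharp heat transport exponent for Rayleigh--B\'enard convection in upright containers at infinite Prandtl number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Rayleigh--B\'enard convection between flat isothermal plates in containers with rigid, insulating, vertical side walls. For every large Rayleigh number we construct a cross-section in which the unforced Boussinesq equations have a steady solution with $\Nu\geq \Ra^{1/3}(\log\Ra)^{-\alpha}$. The container is a periodic layer crossed by a dilute array of vertical posts. It serves every fixed Prandtl number and every slip length on the plates, no-slip included. At infinite Prandtl number and for no-slip plates, or small slip length, we also prove $\Nu\lesssim(\Ra\log\Ra)^{1/3}$ for all solutions, with a constant independent of the cross-section. In this class of containers the largest possible heat transport therefore has exactly the exponent $\frac13$ predicted by Malkus.
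\end{abstract}

\section{Introduction}
A fluid fills the upright container $\Omega=D\times(0,1)$, and is heated from below and cooled from above. The cross-section $D$ is a connected open Lipschitz subset of the torus $\mathbb T^2_\Gamma=(\mathbb R/\Gamma\mathbb Z)^2$. Boxes and circular cylinders are examples, and so is the periodic layer $D=\mathbb T^2_\Gamma$. The velocity $u=(u_h,u_3)$ and the temperature $T$ are functions of $(x,z)\in\Omega$ and of time, and solve the Boussinesq equations
\begin{align}
\Pra^{-1}(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p&=\Ra\,Te_3,\qquad \nabla\cdot u=0,\label{NS}\\
\partial_tT+u\cdot\nabla T-\Delta T&=0.\label{AD}
\end{align}
The Rayleigh number $\Ra$ measures the imposed temperature difference, and the Prandtl number $\Pra\in(0,\infty]$ is the ratio of viscosity to thermal diffusivity. The plates are isothermal and carry the Navier condition with slip length $L_s\in[0,\infty]$, while the side walls are rigid and insulating:
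\begin{equation}\label{BC}
\begin{aligned}
&T=1,\quad u_3=0,\quad u_h=L_s\partial_zu_h&&\text{at }z=0,\\
&T=0,\quad u_3=0,\quad u_h=-L_s\partial_zu_h&&\text{at }z=1,\\
&\partial_nT=0,\quad u=0&&\text{on }\partial D\times(0,1).
\end{aligned}
\end{equation}
Thus $L_s=0$ means no-slip plates and $L_s=\infty$ free-slip plates. We assume $0\le T\le1$, which the maximum principle propagates. The quantity of interest is the Nusselt number
\begin{equation}\label{Nu}
\Nu=\limsup_{t\to\infty}\frac1{t|D|}\int_0^t\!\int_\Omega(u_3T-\partial_zT).
\end{equation}

\citet{Malkus} predicted $\Nu\sim\Ra^{1/3}$; see \citet{AGL} for the competing theories. Most rigorous results are upper bounds in the periodic layer. For no-slip plates $\Nu\lesssim\Ra^{1/2}$ at every Prandtl number \citep{Howard,DC}. At $\Pra=\infty$ the bound $\Ra^{1/3}$ was obtained up to logarithmic factors by \citet{CD}, \citet{DOR} and \citet{OS}, and without them by \citet{CM}. \citet{Seis} extended it to $L_s\lesssim\Ra^{-1/3}$. For free-slip plates in two dimensions \citet{WD} found the exponent $\frac5{12}$, which \citet{DJLW} have lowered to $\frac25$. Finite slip lengths at finite Prandtl number were treated by \citet{DNN} and \citet{BN}.

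None of these works shows that its exponent is attained. \citet{BN} single this out as a central open problem, and ask for solutions that attain an upper bound, if only in a simplified situation. The flows of \citet{TD} and \citet{Kumar} reach the exponent $\frac12$ but are not driven by buoyancy. Steady rolls with $\Nu\sim\Ra^{1/3}$ appear in formal asymptotics \citep{CC} and in computations \citep{WGD}. \citet{FP} prove a lower bound with exponent $\frac7{192}$ for free-slip plates at $\Pra=\infty$, after adding noise to \eqref{AD}.

The aim of this paper is to obtain upper and lower bounds with the same exponent for the unforced equations, when the cross-section is free to vary.

\begin{theorem}\label{main}
There are absolute constants $C$ and $\alpha$ with the following properties.

\emph{(i)} Let $\Pra=\infty$, $\Ra\ge100$ and $0\le L_s\le(\Ra\log\Ra)^{-1/3}$. Then, for every $\Gamma$ and every cross-section $D$, all solutions of \eqref{NS}--\eqref{BC} satisfy
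\begin{equation}\label{upper}
\Nu\le C(\Ra\log\Ra)^{1/3}.
\end{equation}

\emph{(ii)} For every $\Gamma>0$ and every $\Ra\ge\Ra_0(\Gamma)$ there is a cross-section $D\subset\mathbb T_\Gamma^2$ with $|D|\ge(1-1/\log\Ra)\Gamma^2$ such that, for all $L_s\in[0,\infty]$ and all $\Pra\in[1/\log\Ra,\infty]$, problem \eqref{NS}--\eqref{BC} has a steady solution with
\begin{equation}\label{lower}
\Nu\ge\Ra^{1/3}(\log\Ra)^{-\alpha}.
\end{equation}
\end{theorem}

Let $\Nu^*(\Ra)$ be the supremum of $\Nu$ over all cross-sections and all solutions, for $\Pra=\infty$ and no-slip plates. The theorem gives
\[
\lim_{\Ra\to\infty}\frac{\log\Nu^*(\Ra)}{\log\Ra}=\frac13 .
\]
The main part is (ii). Its cross-section depends on $\Ra$ and has fine structure, so the theorem does not decide whether $\frac13$ is attained in the layer without posts. We return to this in Section~\ref{sec:conclusion}.

For (i) we combine the localization of the Nusselt number \citep{OS,BN} with the positivity of $\int u_3T/z$. This positivity was discovered by \citet{DOR} in Fourier variables. We derive it from a test field that is local in $x$ and hence respects any vertical wall.

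For (ii) we use about $\log\Ra$ kinds of hollow posts. After rescaling, the $j$-th post contains two vertical shafts, joined along their whole height by a channel of width $d_j$ and length $1/d_j$. The channel has thermal conductance $d_j^2$ and hydraulic conductance of order $d_j^4$. Fluid rises in one shaft and sinks in the other. This circulation needs a mean temperature gradient $d_j^2$ and turns around over a height $d_j^{-2}$. Each post can thus carry the heat across one scale of heights for a bounded temperature drop, and then pass it to the next. To leading order the normalized volume fluxes $q_j$ solve
\begin{equation}\label{model}
q_j-\ell_j^2q_j''=\frac{f\,\ell_j\,q_j}{1+\sum_i\ell_iq_i^2},\qquad \ell_j=M^j,
\end{equation}
where $f$ is the normalized heat flux. This is a mean-field system in the sense of \citet{Herring}, and its one-mode version also governs rapidly rotating convection \citep{BZ}. Nested layers of this kind go back to \citet{Busse} and \citet{Chan}.

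The difficulty is to pass from \eqref{model} to an exact solution, since the scales $\ell_j$ span a power of $\Ra$ and the motionless state is always a competitor. We avoid inverting any linearization. Instead we force each flux to lie above an obstacle, solve the modified problem by Schauder's theorem, and show with the maximum principle that the obstacle is never touched. All errors are controlled by the total thermal dissipation.

\section*{Organization and notations}
Section~\ref{sec:apriori} contains the a-priori estimates, the container and the modified problem. Theorem~\ref{main} is proved in Section~\ref{sec:proof} and discussed in Section~\ref{sec:conclusion}.

We write $X\lesssim Y$ or $X=O(Y)$ for bounds with an absolute constant, and $\|\cdot\|$ for the $L^2$-norm over the whole domain of a function. Let $L^p_\sigma$ be the set of $v\in L^p(\Omega)^3$ with $\int_\Omega v\cdot\nabla\varphi=0$ for all smooth $\varphi$. Let $\cV$ consist of the fields in $H^1\cap L^2_\sigma$ that vanish on the side walls, and also on the plates if $L_s=0$. They are extended by zero outside $D$. Set
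\[
\cA(u,v)=\int_\Omega\nabla u:\nabla v+\frac1{L_s}\int_{\rm plates}u\cdot v,
\]
omitting the last term if $L_s\in\{0,\infty\}$. Solutions are weak solutions: \eqref{NS} is tested with $\cV$, the viscous term being $\cA$, and \eqref{AD} is tested with bounded $H^1$ functions that vanish on the plates.

\section{Identities and a-priori bounds}\label{sec:apriori}

\subsection{Arbitrary cross-sections}
Fix a sequence of times along which the limit superior in \eqref{Nu} is attained. Let $\langle\cdot\rangle$ be a generalized (Banach) limit, along this sequence, of the averages over $(0,t)\times D$. The first lemma relates the Nusselt number to weighted convective fluxes.

\begin{lemma}[Localization]\label{L:loc}
If $\phi$ is Lipschitz and nonincreasing on $[0,1]$ and $\phi(1)=0$, then
\[
\Nu\int_0^1\phi\,dz-\phi(0)\le\Big\langle\int_0^1\phi\,u_3T\,dz\Big\rangle\le\Nu\int_0^1\phi\,dz .
\]
\end{lemma}
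\begin{proof}
Test \eqref{AD} with $\int_0^z\phi-z\int_0^1\phi$. As $T$ is bounded, this gives $\langle\int\phi\,(u_3T-\partial_zT)\,dz\rangle=\Nu\int\phi\,dz$. Moreover $\int\phi\,\partial_zT\,dz=-\phi(0)-\int\phi'T\,dz$ lies in $[-\phi(0),0]$.
\end{proof}

The next lemma controls the vertical velocity near a plate, whatever the side walls.

\begin{lemma}[Weighted energy]\label{L:weighted}
Let $\Pra=\infty$, $0<\delta\le1$ and $L_s\le\delta/4$. Then, with $\zeta=z+\delta$,
\begin{equation}\label{weighted}
\Big\langle\int_0^1\zeta\,|\partial_z(u_3/\zeta)|^2\,dz\Big\rangle\lesssim\Ra\,\Nu\,\log(e/\delta).
\end{equation}
\end{lemma}
\begin{proof}
Let primes denote $\partial_z$ and put $\Psi=\int_0^zu_h$, so that $u_3=-\nabla_h\cdot\Psi$. Define
\[
v=\big((\phi\Psi)',\phi u_3\big),\qquad \phi=\frac{(1-z)^2}{\zeta}=\frac{(1+\delta)^2}{\zeta}+\zeta-2(1+\delta).
\]
Then $v\in\cV$, with $v=0$ at $z=1$ and $v=u/\delta$ at $z=0$, and
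\begin{equation}\label{four}
\nabla u:\nabla v=\Psi''\cdot(\phi\Psi)''+\nabla_h\Psi':(\phi\nabla_h\Psi)'+u_3'(\phi u_3)'+\phi|\nabla_hu_3|^2 .
\end{equation}
The affine part of $\phi$ contributes $O(\|u\|_{H^1}^2)$ to the integral of \eqref{four}. This is $O(\cA(u,u))$ by the Poincar\'e inequality in $z$, since $L_s\le1$. For the part $1/\zeta$ we use that, if $\Phi(0)=0$,
\[
\int_0^1(\zeta\Phi)'\Phi'=\int_0^1\zeta|\Phi'|^2+\tfrac12|\Phi(1)|^2,\qquad
\int_0^1(\zeta\Phi)''\Phi''=\int_0^1\zeta|\Phi''|^2+|\Phi'(1)|^2-|\Phi'(0)|^2 .
\]
Apply the first identity to $u_3/\zeta$ and $\nabla_h\Psi/\zeta$, and the second to $\Psi/\zeta$. The only negative term is $-(1+\delta)^2\delta^{-2}|u_h|^2$ at $z=0$. It vanishes if $L_s=0$, and otherwise is dominated by the friction term $(L_s\delta)^{-1}|u_h|^2$ in $\cA(u,v)$. Therefore
\[
\int_\Omega\zeta|(u_3/\zeta)'|^2\le\cA(u,v)+C\cA(u,u)=\Ra\int_\Omega(\phi+C)u_3T .
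\]
We conclude with Lemma~\ref{L:loc} and $\langle\int u_3T\,dz\rangle=\Nu-1$.
\end{proof}

\subsection{The layer with posts}\label{sec:posts}
In the rest of this section $\Ra$ is large. Let $W\in H^1_0((0,1)^2)$ and the number $\mu>0$ be defined by $-\Delta W=\mu/2$ and $\int W=1$. The Poiseuille profile $W$ is Lipschitz and belongs to $H^2$. Put $\Lambda=\sqrt{12/\mu}$. Two further absolute constants $M\ge4$ and $\sigma\in(0,1)$ are specified in \eqref{Msigma}. Set
\[
\tau=(\log\Ra)^2,\qquad H=(\Ra/\tau)^{1/3},\qquad \varepsilon=\tau^{-10},\qquad \eta=\tau^{-30},
\]
and choose $R\in[\eta^{-30},2\eta^{-30}]$ such that $\Gamma H/R$ is an integer. For $j\geq0$ let
\[
\ell_j=M^j,\qquad d_j=R^{-10}\ell_j^{-1/2},\qquad\lambda_j=\Lambda d_j^{-2},
\]
and define $N$ by $\lambda_N\le H<M\lambda_N$. Then $N\le\sqrt\tau$ and $\log(1/d_N)\lesssim\sqrt\tau$.

We multiply lengths by $H$, velocities by $1/H$ and temperatures by $\tau$, and look for solutions of period $R$. The steady equations become
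\begin{align}
\cA(u,v)+\Pra^{-1}\int_\Omega(u\cdot\nabla u)\cdot v&=\int_\Omega Tv_3\qquad(v\in\cV),\label{sNS}\\
u\cdot\nabla T&=\Delta T,\label{sAD}
\end{align}
in $\Omega=D\times(0,H)$, where now $D\subset\mathbb T_R^2$, $T=\tau$ at $z=0$ and $T=0$ at $z=H$. The slip length is rescaled too, but its value will play no role. The heat flux $F=\int_D(u_3T-\partial_zT)\,dx$ does not depend on $z$, and
\begin{equation}\label{NuF}
\Nu=\frac{FH}{\tau|D|}.
\end{equation}

\emph{The cross-section.} Place in $\mathbb T^2_R$ closed squares $K_1,\dots,K_N$ of side $100$, at mutual distances at least $100$. These are the posts, and $D_0$ denotes their complement. We obtain $D$ by adding to $D_0$ the following cavities in each $K_j$.
\begin{itemize}
\item Two unit squares $A_j$ and $B_j$, the shafts. One side of $A_j$ faces a side of $K_j$ at distance $1$.
\item A grille of $n=\lceil H^4\rceil$ equally spaced straight slots, of length $1$ and width $1/(2n)$, joining that side of $A_j$ to $D_0$.
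\item A channel $S_j=\{\gamma_j(\xi)+t\gamma_j'(\xi)^\perp:\ 0\le\xi\le1/d_j,\ |t|<d_j/2\}$ from the middle of another side of $A_j$ to the middle of a side of $B_j$. The curve $\gamma_j$ has unit speed and curvature $O(1)$. Near its ends it is straight and perpendicular to the shafts.
\end{itemize}
The channel has area $1$. Coiled into a double spiral with spacing $2d_j$, it fits into $K_j$ without touching itself or the other cavities, except at its two mouths. The set $D$ is connected and Lipschitz, and the posts occupy a fraction $O(N/R^2)\le1/\log\Ra$ of the torus.

Let $\chi_j$ be the function on $D$ equal to $d_j\xi$ on $S_j$, to $1$ on $B_j$ and to $0$ elsewhere. For $v$ defined on $\Omega$ put
\[
|v|_*(z)=\|v\|_{L^2(D)}+\sum_{j=1}^Nd_j^{-1}\|v\|_{L^2(S_j)},\qquad\|v\|_*=\big\||v|_*\big\|_{L^2(0,H)}.
\]
A field $v\in\cV$ vanishes on the channel walls and on most of each $K_j$. The Poincar\'e and Sobolev inequalities at fixed height therefore give
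\begin{equation}\label{poinc}
\|v\|_{L^2(S_j)}\lesssim d_j\|\nabla v\|_{L^2(S_j)},\qquad\|v\|_{L^4(K_j)}\lesssim\|\nabla v\|_{L^2(K_j)},\qquad\|v\|_*\lesssim R^2\|\nabla v\| .
\end{equation}

Given $T\in H^1(\Omega)$, let $E=\|\nabla T\|$ and $e(z)=\|\nabla T\|_{L^2(D)}$. Let $\bar T(z)$ be the mean of $T$ over $D_0$, and define
\[
\theta_j(z)=d_j^{-2}\int_D\nabla_hT\cdot\nabla\chi_j\,dx,\qquad T^r=T-\bar T-\sum_j\theta_j\chi_j .
\]
The following lemma shows that $\theta_j$ is essentially the excess temperature of the shaft $B_j$.

\begin{lemma}[Temperature profile]\label{L:temp}
At almost every height, for every $v\in L^2(D)$,
\begin{equation}\label{temp}
|\theta_j|+\|T-\bar T\|_{L^2(S_j\cup B_j)}\lesssim e/d_j,\qquad\int_D|v||T^r|\,dx\lesssim R^2e\,|v|_* .
\end{equation}
\end{lemma}
\begin{proof}
Extend $T$ from $D_0$ into the squares $K_j$ and use the Poincar\'e inequality on the torus. This gives $\|T-\bar T\|_{L^2(D_0)}\lesssim Re$. Integration along the straight lines through the slots carries this bound to the grille and to half of $A_j$. The Poincar\'e inequality in $A_j$ then extends it to all of $A_j$.

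The Jacobian of the coordinates $(\xi,t)$ is $1+O(d_j)$, so $\theta_j=d_j^{-1}\iint\partial_\xi T\,d\xi\,dt+O(e)$. The first term is $O(e/d_j)$, and it is the difference of the means of $T$ over the two mouths. The mean over a mouth differs from the mean over the adjacent shaft by $O(e\log(1/d_j))$: compare successive means over squares of sides $d_j,2d_j,4d_j,\dots$, each step costing $O(e)$. Hence $\|T^r\|_{L^2(B_j)}\lesssim Re$, and $T^r$ has $L^2$-norm $O(R^2e)$ outside the channels. Integrating along the channel gives $\|T-\bar T\|_{L^2(S_j)}\lesssim e/d_j$, and the same bound follows for $T^r$. These estimates imply \eqref{temp}.
\end{proof}

We now describe the flow in a post. In $S_j$ let $V_j=\pi_j(t)\gamma_j'(\xi)$, where $\pi_j(t)=6d_j^{-3}(d_j^2/4-t^2)$. This field is divergence free and has unit flux. Continue it into both shafts, multiplied by a factor that decreases linearly to zero over the distance $d_j$. Let $W_j$ be equal to $W$ on $B_j$, to $-W$ on $A_j$ and to zero elsewhere.

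Every mean-zero $L^2$ function on a unit square is the divergence of an $H^1_0$ field of comparable norm \citep[Theorem III.3.1]{Galdi}. So we can correct $V_j$ inside the shafts to obtain $V_j\in H^1_0(D)^2$ with
\begin{equation}\label{V}
\nabla_h\cdot V_j=-W_j,\qquad\|V_j\|_{L^4}+\|\nabla V_j\|_{L^2(A_j\cup B_j)}\lesssim d_j^{-1},\qquad\|\nabla V_j\|\lesssim d_j^{-2}.
\end{equation}
For $Q\in H^1_0(0,H)$ the field $\cB_jQ=(Q'V_j,QW_j)$ belongs to $L^2_\sigma$. It is a circulation with volume flux $Q(z)$. Given $T$, define $Q_j\in H^2\cap H^1_0(0,H)$ by
\begin{equation}\label{Q}
\mu(Q_j-\lambda_j^2Q_j'')=\theta_j .
\end{equation}
By \eqref{temp} and interpolation,
\begin{equation}\label{Qbounds}
d_j\|Q_j\|+d_j^{-1}\|Q_j'\|+d_j^{-3}\|Q_j''\|+\|Q_j\|_{L^\infty}+d_j^{-2}\|Q_j'\|_{L^\infty}\lesssim E .
\end{equation}
The point of the next lemma is that its error contains no negative power of $d_N$. The energetic flows at large scales will therefore not disturb the small ones.

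\begin{lemma}[Velocity profile]\label{L:vel}
Let $u\in\cV$ solve \eqref{sNS}, and let $E/\Pra$ be smaller than a suitable absolute constant. Then $u^r=u-\sum_j\cB_jQ_j$ satisfies $\|u^r\|_*\lesssim R^6E$.
\end{lemma}
\begin{proof}
For $v\in\cV$ let $\hat v_j(z)=\int_D\chi_jv_3\,dx$. This function vanishes at the plates, and
\[
\hat v_j'=\int_Dv_h\cdot\nabla\chi_j\,dx=d_j\iint v_h\cdot\gamma_j'\,d\xi\,dt .
\]
Hence $\|\hat v_j\|+\lambda_j\|\hat v_j'\|\lesssim\|\nabla v\|$ by \eqref{poinc}. We claim that, with errors measured in $L^2(0,H)$,
\begin{align}
\int_D\nabla V_j:\nabla_hv_h\,dx&=\mu\lambda_j^2\hat v_j'+O(d_j^{-1}\|\nabla v\|),\label{claim1}\\
\int_D\nabla W_j\cdot\nabla_hv_3\,dx&=\mu\hat v_j+O(d_j\|\nabla v\|).\label{claim2}
\end{align}

\emph{Argument for \eqref{claim1}.} By \eqref{V}, the shafts, the curvature and the Jacobian contribute only to the error. What remains is
\[
\iint\pi_j'\,\partial_t(v_h\cdot\gamma_j')\,d\xi\,dt=12d_j^{-3}\iint v_h\cdot\gamma_j'\,d\xi\,dt=12d_j^{-4}\hat v_j'=\mu\lambda_j^2\hat v_j' .
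\]

\emph{Argument for \eqref{claim2}.} At each height, the trace inequality on a square of side $d_j$ bounds the integral of $|v|$ over a mouth of $S_j$ by $Cd_j\|\nabla v\|_{L^2(D)}$. In the same way, the integral over all the mouths of the grille is at most $Cn^{-1/2}\|\nabla v\|_{L^2(D)}$. Integrating by parts in the shafts, we find that the left side of \eqref{claim2} equals $\frac\mu2(\int_{B_j}v_3-\int_{A_j}v_3)$ up to an admissible error. The integral of $|v_3|$ over $S_j$ is admissible by \eqref{poinc}. So is the integral of $v_3$ over $A_j\cup S_j\cup B_j$: it vanishes at $z=0$, its derivative is the flux through the grille, and $Hn^{-1/2}\lesssim d_j$. This proves \eqref{claim2}.

Let $Q_j^\circ$ be $Q_j$ times a smooth cutoff that vanishes at the plates and equals $1$ at distances at least $1$ from them. By \eqref{Qbounds}, $\|Q_j-Q_j^\circ\|_{H^2}\lesssim d_j^2E$. The field $U=\sum_j\cB_jQ_j^\circ$ lies in $\cV$ and vanishes on the plates. On $K_j\times(0,H)$ it satisfies
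\begin{equation}\label{U}
\sup_z\big(\|U\|_{L^4(K_j)}+\|\nabla_hU\|_{L^2(K_j)}\big)+\|U_3\|_{L^\infty}+\|\partial_zU\|_{L^2}+\|U_h\|_{L^2_zL^4_x}\lesssim E .
\end{equation}
Using \eqref{claim1}, \eqref{claim2}, \eqref{Qbounds} and then \eqref{Q}, we obtain
\begin{align*}
\cA(U,v)&=\sum_j\mu\int_0^H(Q_j\hat v_j+\lambda_j^2Q_j'\hat v_j')\,dz+O(NE\|\nabla v\|)\\
&=\sum_j\int_0^H\theta_j\hat v_j\,dz+O(NE\|\nabla v\|)=\int_\Omega Tv_3+O(R^4E\|\nabla v\|).
\end{align*}
The last step uses $\int_Dv_3\,dx=0$, \eqref{temp} and \eqref{poinc}. Now take $v=u-U$. By \eqref{U} and \eqref{poinc},
\[
\Big|\int_\Omega(u\cdot\nabla u)\cdot v\Big|=\Big|\int_\Omega(U\cdot\nabla U)\cdot v-\int_\Omega(v\cdot\nabla v)\cdot U\Big|\lesssim NE^2\|\nabla v\|+E\|\nabla v\|^2 .
\]
Subtracting the identity for $\cA(U,v)$ from \eqref{sNS} gives $\|\nabla v\|\lesssim R^4E$, hence $\|v\|_*\lesssim R^6E$. Finally $\|\cB_j(Q_j-Q_j^\circ)\|_*\lesssim E$.
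\end{proof}

\subsection{A modified problem}
Let $b$ be the continuous piecewise linear function equal to $1$ on $[\frac14,M]$ and to $0$ outside $[\frac18,2M]$. Our obstacle is
\[
\beta(s)=\sigma b(s)-\varepsilon-\Big(s-\frac1{8\eta}\Big)_+ .
\]
With the amplitude $a=|D|^{1/2}d_0\le R^{-9}$, define
\begin{equation}\label{tilde}
\tilde Q_j(z)=\max\Big\{Q_j(z),\ a\beta\Big(\frac{\min\{z,H-z\}}{\lambda_j}\Big)\Big\},\qquad\tilde u=u+\sum_j\cB_j(\tilde Q_j-Q_j).
\end{equation}
Since $\beta(0)<0$, we have $\tilde Q_j\in H^1_0(0,H)$ and $\tilde u\in L^2_\sigma$. We let $\tilde u$ transport the temperature, and we cap the heat flux.

\begin{lemma}[Existence]\label{L:exist}
There are $\tau_0\in(0,\tau]$, $u\in\cV$ and $T\in H^1(\Omega)$, with $0\le T\le\tau_0$, such that \eqref{sNS} holds and
\begin{equation}\label{mAD}
\tilde u\cdot\nabla T=\Delta T,\qquad T|_{z=0}=\tau_0,\quad T|_{z=H}=0,\quad\partial_nT=0\text{ on the side walls}.
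\end{equation}
The flux $F=\int_D(\tilde u_3T-\partial_zT)\,dx$ is constant, $E^2=F\tau_0$ and $F\le\mu a^2\tau^4$. If the last inequality is strict, then $\tau_0=\tau$.
\end{lemma}
\begin{proof}
Let $(w,\tilde w)\in L^4_\sigma\times L^2_\sigma$. Problem \eqref{mAD} with drift $\tilde w$ and bottom temperature $1$ has a weak solution $0\le\Theta\le1$, obtained by approximation with smooth drifts. It is the only bounded one, since the difference of two bounded solutions is an admissible test function (compare \citealp{Zhikov}). Testing with functions of $z$ shows that its flux $F_1$ is constant. Testing with $\Theta-1+z/H$ gives
\[
F_1=\frac1H\Big(|D|+\int_\Omega\tilde w_3\Theta\Big)=\|\nabla\Theta\|^2>0 .
\]
Put $\tau_0=\min\{\tau,\mu a^2\tau^4/F_1\}$ and $T=\tau_0\Theta$. By the Lax--Milgram lemma there is a unique $u\in\cV$ solving \eqref{sNS} with $w\cdot\nabla u$ in place of $u\cdot\nabla u$. Define $\tilde u$ by \eqref{Q} and \eqref{tilde}.

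Uniformly in $(w,\tilde w)$, the functions $u$ and $T$ are bounded in $H^1$ and the $Q_j$ in $H^2$. Taking the maximum with a fixed Lipschitz function is continuous on $H^1(0,H)$. So the map $(w,\tilde w)\mapsto(u,\tilde u)$ has precompact range in $L^4_\sigma\times L^2_\sigma$. It is also continuous. Indeed, along a convergent sequence of data $\Theta$ converges weakly in $H^1$ by uniqueness. Then $\tau_0$ converges, $Q_j$ converges in $H^1$ and $u$ converges in $L^4$. Schauder's theorem provides a fixed point.
\end{proof}

Fix such a solution. Since $E\le a\tau^3$ and $\Pra\ge\tau^{-1/2}$, Lemma~\ref{L:vel} applies, and $\tilde u=\sum_j\cB_j\tilde Q_j+u^r$. We pass to the variable $y=z/\lambda_0\in(0,Y)$, where $\ell_N\le Y<M\ell_N$, and write
\[
h=\min\{y,Y-y\},\qquad s_j=h/\ell_j,\qquad\|\psi\|_j^2=\frac1{\ell_j}\int_0^Y\psi^2dy,\qquad[\psi]_j^2=\|\psi\|_j^2+\|\ell_j\psi'\|_j^2 .
\]
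From now on primes denote $\partial_y$. Note that $\|\psi\|_{L^\infty}\lesssim[\psi]_j$ for $0\le j\le N$. We normalize the unknowns by
\[
Q_j=aq_j,\quad\tilde Q_j=a\tilde q_j,\quad\theta_j=\mu a\vartheta_j,\quad\partial_z\bar T=-\mu d_0^2g,\quad F=\mu a^2f .
\]
Then $f\le\tau^4$ and
\begin{equation}\label{q}
q_j-\ell_j^2q_j''=\vartheta_j,\qquad\tilde q_j=\max\{q_j,\beta(s_j)\},\qquad\int_0^yg=\frac{\tau_0-\bar T}{\mu\Lambda}.
\end{equation}
From $E^2\le\mu a^2f\tau$, \eqref{temp} and \eqref{Qbounds} we get
\begin{equation}\label{crude}
\|\vartheta_j\|_j+[q_j]_j\lesssim\sqrt{f\tau},\qquad|q_j|\lesssim\sqrt{f\tau}\min\{1,s_j\},\qquad[\tilde q_j]_j+\|\tilde q_j\|_{L^\infty}\le\tau^3 .
\end{equation}
For the last bound, observe that $q_j$ can meet the final ramp of $\beta$ only where $s_j-1/(8\eta)\le\|q_j\|_{L^\infty}$. Since $|\tilde q_j|\le|q_j|$ for $s_j\le\frac18$, it also follows that
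\begin{equation}\label{coarse}
\int_{\{h\le y_0\}}|\tilde q_j\vartheta_j|\,dy\lesssim f\tau\,y_0^{3/2}\ell_j^{-1/2}\qquad\text{for }y_0\le\ell_j/8 .
\end{equation}
The last lemma of this section extracts two one-dimensional balances from \eqref{mAD}: one for each shaft $B_j$, and one for the whole cross-section.

\begin{lemma}[Heat balances]\label{L:bal}
For $1\le j\le N$ and $\psi\in H^1_0(0,Y)$,
\begin{equation}\label{shaft}
\Big|\int_0^Y(\ell_j^{-1}\vartheta_j-g\tilde q_j)\psi\,dy\Big|\le R^{-1}[\psi]_j .
\end{equation}
Moreover
\begin{equation}\label{flux}
f=g+\sum_j\tilde q_j\vartheta_j+r+m',
\end{equation}
where $m\in H^1_0(0,Y)$, $|m|\le R^{-1}$, and $\int_{\{h\le y_0\}}|r|\,dy\le R^{-1}(1+y_0)$ for all $y_0>0$.
\end{lemma}
\begin{proof}
Let $[\psi]_j=1$. As a function of $z$ it satisfies $|\psi|\lesssim1$, $\|\psi\|\lesssim d_j^{-1}$ and $\|\partial_z\psi\|\lesssim d_j$. Testing \eqref{mAD} with $\chi_j\psi$ gives
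\[
\int_0^H(d_j^2\theta_j+\tilde Q_j\partial_z\bar T)\psi\,dz=\int_\Omega(T-\bar T)\,\cB_j\tilde Q_j\cdot\nabla(\chi_j\psi)+\int_\Omega T\,u^r\cdot\nabla(\chi_j\psi)-\int_\Omega\chi_j\,\partial_z\psi\,\partial_zT .
\]
Since $|V_j\cdot\nabla\chi_j|\lesssim1$, \eqref{crude} gives $\|\cB_j\tilde Q_j\cdot\nabla(\chi_j\psi)\|\lesssim a\tau^3d_j$. By \eqref{temp}, the first term on the right is $O(a\tau^3E)$. The second is $O(\tau d_j\|u^r\|_*)$, because $|T|\le\tau$, and the third is $O(d_jE)$. Their sum is $O(a(a\tau^6+\tau^4R^6d_0))=O(aR^{-2})$. The left side is $\mu\Lambda a$ times the integral in \eqref{shaft}, which proves \eqref{shaft}.

As $\int_D\tilde u_3\,dx=0$, we have
\[
F=-|D|\partial_z\bar T+\sum_j\tilde Q_j\theta_j+r_1+r_2+r_3-\partial_z\int_D(T-\bar T)\,dx,
\]
where
\[
r_1=\sum_j\tilde Q_j\int_DW_jT^r\,dx,\qquad r_2=\int_Du^r_3T^r\,dx,\qquad r_3=\sum_j\theta_j\int_D\chi_ju_3^r\,dx .
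\]
Divide by $\mu a^2$. The last term becomes $m'$ with $|m|\lesssim N\tau/R^2$, because $|D\setminus D_0|\le4N$ and $a^2\lambda_0=\Lambda|D|$. The function $\int_D\chi_ju_3^r\,dx$ vanishes at the plates, and its $z$-derivative $\int_Du_h^r\cdot\nabla\chi_j\,dx$ has norm $O(d_j^2\|u^r\|_*)$. By Lemmas~\ref{L:temp} and \ref{L:vel}, the integral of $|r_1|+|r_2|+|r_3|$ over the heights within $z_0$ of a plate is therefore
\[
O\big(a^2\tau^6(R^3\sqrt{z_0}+R^8+R^6d_0z_0)\big).
\]
Put $z_0=\lambda_0y_0$, divide by $\mu a^2\lambda_0$ and recall that $d_0=R^{-10}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{The upper bound}
We work in the original variables. Let $\delta=4(\Ra\log\Ra)^{-1/3}$, so that $4L_s\le\delta\le1$. For $z\le\delta$ the Cauchy--Schwarz inequality gives $|u_3|^2\le4\delta^2\int_0^1\zeta|\partial_z(u_3/\zeta)|^2dz$. Lemma~\ref{L:loc} with $\phi=(1-z/\delta)_+$ and Lemma~\ref{L:weighted} yield
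\[
\Nu\le\frac2\delta+\frac2\delta\Big\langle\int_0^\delta|u_3|\,dz\Big\rangle\lesssim\frac1\delta+\delta\big(\Ra\,\Nu\log\Ra\big)^{1/2}.
\]
Hence $\Nu\lesssim\delta^{-1}+\delta^2\Ra\log\Ra$, which is \eqref{upper}.

\subsection{The lower bound}
We show that the solution of Lemma~\ref{L:exist} has $\tau_0=\tau$, $f\ge1$ and $\tilde q_j=q_j$. For $0\le j\le N$ define
\[
\rho_j=1+\sum_{\substack{1\le i\le N\\ \ell_i\le\eta^{-12}\ell_j}}\ell_i\tilde q_i^2,\qquad Z_j=\{y:\ \eta\ell_j-1\le h\le\ell_j/\eta\}.
\]
If $h\ge M/4$, then $\ell_i/4\le h\le M\ell_i$ for some $1\le i\le N$, and the obstacle forces $\tilde q_i\ge\sigma/2$. Consequently
\begin{equation}\label{rho}
\rho_j\gtrsim1+h\ge\eta\ell_j\qquad\text{on }Z_j .
\end{equation}
We first solve the two balances for the mean temperature gradient.

\begin{lemma}[Mean gradient]\label{L:grad}
If $0\le j\le N$ and $\psi\in H^1(0,Y)$ vanishes outside $Z_j$, then
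\[
\Big|\int_0^Y\Big(g-\frac f{\rho_j}\Big)\psi\,dy\Big|\le\eta^2[\psi]_j .
\]
\end{lemma}
\begin{proof}
Let $[\psi]_j=1$ and $\phi=\psi/\rho_j$. By \eqref{crude}, $\|\rho_j'\|\lesssim\tau^6\eta^{-6}\ell_j^{1/2}$. With \eqref{rho} this gives
\[
\|\phi\|_{L^\infty}\lesssim(\eta\ell_j)^{-1},\qquad\|\phi'\|\lesssim\tau^6\eta^{-8}\ell_j^{-3/2}.
\]
Multiply \eqref{flux} by $\phi$ and integrate. The terms $r$ and $m'$ contribute $O(R^{-1}\tau^6\eta^{-9})$. By \eqref{coarse} with $y_0=\ell_j/\eta$, the indices $i$ with $\ell_i>\eta^{-12}\ell_j$ contribute $O(\tau^5\eta^{7/2})$. For the other indices, \eqref{shaft} with the test function $\phi\tilde q_i\in H^1_0$ allows us to replace $\tilde q_i\vartheta_i$ by $g\ell_i\tilde q_i^2$. The total cost is at most
\[
R^{-1}\sum_i\ell_i[\phi\tilde q_i]_i\lesssim R^{-1}\tau^3\sum_i\ell_i\big(\|\phi\|_{L^\infty}+\ell_i^{1/2}\|\phi'\|\big)\lesssim R^{-1}\tau^9\eta^{-26}.
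\]
Since $R^{-1}\le\eta^{30}$ and $\eta=\tau^{-30}$, we conclude that $\int(f-\rho_jg)\phi\,dy=O(\eta^3)$.
\end{proof}

Next we remove the cap and bound the flux from below.

\begin{lemma}[Heat flux]\label{L:f}
We have $\tau_0=\tau$ and $f\ge1$.
\end{lemma}
\begin{proof}
Integrate \eqref{flux} over $(0,y_0)$ with $y_0\le\frac18$. By \eqref{q} and \eqref{coarse}, $fy_0\le C\tau+Cf\tau y_0^{3/2}$. The choice $y_0=(2C\tau)^{-2}$ gives $f\lesssim\tau^3$. So $f<\tau^4$, and $\tau_0=\tau$.

Let $\psi_0,\dots,\psi_N$ be the hat functions of $h$ with nodes $\ell_0,\dots,\ell_N$, where $\psi_0=1$ for $h\le1$ and $\psi_N=1$ for $h\ge\ell_N$. They sum to $1$ and satisfy $[\psi_j]_j\lesssim1$. By Lemma~\ref{L:grad} and \eqref{rho},
\[
\frac\tau{\mu\Lambda}=\sum_{j=0}^N\int_0^Yg\psi_j\,dy\lesssim N(f+1).
\]
As $N\le\sqrt\tau$, this forces $f\ge1$.
\end{proof}

It remains to remove the obstacle. Let $\cK_j$ be the inverse of $1-\ell_j^2\partial_y^2$ with Dirichlet conditions. Its kernel with respect to $d\bar y/\ell_j$ is
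\[
k_j(y,\bar y)=\frac{\sinh(\min\{y,\bar y\}/\ell_j)\,\sinh((Y-\max\{y,\bar y\})/\ell_j)}{\sinh(Y/\ell_j)} .
\]
Let $J_j=\{\frac14\le s_j\le\frac12\}$. From this formula and $Y\ge\ell_j$,
\begin{equation}\label{green}
\begin{gathered}
0\le k_j(y,\bar y)\le\min\{s_j(\bar y),e^{-|y-\bar y|/\ell_j}\},\qquad[k_j(y,\cdot)]_j\le1,\\
\cK_j1\le1,\qquad\cK_j\mathbf 1_{J_j}\ge c_0\min\{1,s_j\}e^{-s_j},
\end{gathered}
\end{equation}
where $c_0\in(0,1)$ is a numerical constant that does not depend on $M$ or $\sigma$. We fix
\begin{equation}\label{Msigma}
M=(3200/c_0)^2,\qquad\sigma=c_0e^{-2M}/160 .
\end{equation}

\begin{lemma}[No contact]\label{L:contact}
For $1\le j\le N$ we have $q_j>\beta(s_j)$ on $[0,Y]$.
\end{lemma}
\begin{proof}
Each step is carried out for all $j$ before the next one begins. We write $s=s_j$. For $s\ge1/(4\eta)$ the claim follows from \eqref{crude}, since $\beta\le-1/(8\eta)$ there.

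\emph{Step 1: an equation with a nonnegative potential.} Let $\omega$ be the piecewise linear function of $s$ equal to $1$ on $[2\eta,1/(2\eta)]$ and to $0$ outside $[\eta,1/\eta]$. Put
\[
P_j=\omega\,\mathbf 1_{\{s\le1/(8\eta)\}}\frac{f\ell_j}{\rho_j},\qquad p_j=\cK_j(P_j\tilde q_j).
\]
By \eqref{rho} and the definitions of $\rho_j$ and $\beta$,
\begin{equation}\label{P}
0\le P_j\lesssim f/s,\qquad P_j\tilde q_j^2\le f,\qquad P_j\tilde q_j\ge-\varepsilon P_j .
\end{equation}
We claim that
\begin{equation}\label{close}
|q_j-p_j|\le\varepsilon^2\qquad\text{for }s\le1/(4\eta).
\end{equation}
Fix such a point $y$ and let $k=k_j(y,\cdot)$. By \eqref{green}, $\|(1-\omega)k\|_j\lesssim\eta$ and $[\omega k]_j\lesssim1$. Now use \eqref{crude}, then \eqref{shaft} with $\psi=\omega k$, then Lemma~\ref{L:grad} with $\psi=\omega k\tilde q_j$:
\[
q_j(y)=\frac1{\ell_j}\int_0^Yk\,\vartheta_j=\int_0^Y\omega k\,\tilde q_j\frac f{\rho_j}+O(\tau^3\eta).
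\]
By \eqref{rho}, the region $s>1/(8\eta)$ contributes $O(f\tau^3\eta)=O(\tau^{-23})$ to the last integral. This proves \eqref{close}.

\emph{Step 2: upper bound.} Let $\Phi=\min\{1,s^{3/4}\}$ and $\bar p=3\sqrt f\,\Phi+\varepsilon^2$. The function $\bar p$ is concave in $y$, and $\bar p-\ell_j^2\bar p''\ge\sqrt f/(3\Phi)$ in the sense of distributions. Where $p_j>\bar p$ and $P_j\ne0$, \eqref{close} gives $\tilde q_j\ge3\sqrt f\,\Phi$, and then $P_j\tilde q_j\le\sqrt f/(3\Phi)$ by \eqref{P}. The maximum principle yields $p_j\le\bar p$. It follows that
\begin{equation}\label{up}
|\tilde q_j|\le5\sqrt f\min\{1,s^{3/4}\}\qquad\text{for }s\le1/(8\eta).
\end{equation}
Indeed, if $\Phi\ge\varepsilon$ we use \eqref{close} and $-\varepsilon\le\beta\le5\Phi$. If $\Phi<\varepsilon$, then \eqref{crude} gives $|\tilde q_j|\le|q_j|\lesssim\sqrt{f\tau}\,\varepsilon^{1/3}\Phi$.

\emph{Step 3: each post dominates at its own scale.} On $J_j$ we estimate $\tilde q_i$, $i\neq j$, by \eqref{up} if $\ell_i\ge4\eta\ell_j$ and by \eqref{crude} otherwise. Since $f\ge1$,
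\[
\rho_j-\ell_j\tilde q_j^2\le1+8\eta\tau^6\ell_j+25f\sum_{i<j}\ell_i+25f\sum_{i>j}\ell_i(\ell_j/\ell_i)^{3/2}\le100M^{-1/2}f\ell_j .
\]
Let $q_*=\min_{J_j}\tilde q_j\ge\sigma/2$. Using \eqref{up} once more, we find on $J_j$
\[
P_j\tilde q_j\ge\frac{\tilde q_j}{100M^{-1/2}+\tilde q_j^2/f}\ge X:=\min\Big\{\frac{M^{1/2}q_*}{200},\frac{\sqrt f}{10}\Big\}.
\]
Elsewhere $P_j\tilde q_j\ge-Cf\varepsilon/s$, and $\cK_j(1/s)\lesssim1$ by \eqref{green}. As $f\varepsilon\le\tau^{-6}$, \eqref{green} and \eqref{close} give
\begin{equation}\label{low}
q_j\ge c_0X\min\{1,s\}e^{-s}-C\tau^{-6}\qquad\text{for }s\le1/(4\eta).
\end{equation}
In particular $q_*\ge c_0X/8-C\tau^{-6}$. If $X=M^{1/2}q_*/200$, this reads $q_*\ge2q_*-C\tau^{-6}$, which contradicts $q_*\ge\sigma/2$. So $X=\sqrt f/10$, and \eqref{low} and \eqref{Msigma} give
\begin{equation}\label{bump}
q_j\ge\sigma\sqrt f>\beta(s)\qquad\text{for }\tfrac18\le s\le2M .
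\end{equation}

\emph{Step 4: the tails.} Outside the range in \eqref{bump} we have $\beta\le-\varepsilon$, so it suffices to show $q_j>-\varepsilon$ for $s\le1/(4\eta)$. Applied to all indices, \eqref{bump} improves \eqref{rho} to $\rho_j\ge\sigma^2fh/M$ for $M/4\le h\le\ell_j/\eta$. Hence $P_j\le\frac12$ for $s\ge s_*:=2M/\sigma^2$. For $\tau^{-5}\le s\le s_*$, \eqref{low} shows that $q_j>0$. With \eqref{P} we obtain
\[
P_j\tilde q_j\ge-\frac{Cf\varepsilon}s\,\mathbf 1_{\{s\le\tau^{-5}\}}-\frac\varepsilon2 .
\]
By \eqref{green}, $p_j\ge-Cf\tau^{-5}\varepsilon-\varepsilon/2$. Since $f\le\tau^4$, \eqref{close} now gives $q_j>-\varepsilon$.
\end{proof}

By Lemma~\ref{L:contact}, $\tilde u=u$. By Lemma~\ref{L:f}, $(u,T)$ is then a solution of \eqref{sNS}--\eqref{sAD} with bottom temperature $\tau$ and flux $F\ge\mu a^2=\mu|D|d_0^2$. Extend it periodically to $\mathbb T^2_{\Gamma H}$ and undo the scaling. By \eqref{NuF},
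\[
\Nu\ge\frac{\mu d_0^2H}\tau=\mu R^{-20}\tau^{-4/3}\Ra^{1/3}.
\]
Since $\tau=(\log\Ra)^2$ and $R\le2\tau^{900}$, this proves \eqref{lower}.\hfill$\square$

\section{Conclusion}\label{sec:conclusion}
Theorem~\ref{main} shows that buoyancy alone can sustain heat transport with the Malkus exponent between flat rigid plates, with constant material properties and no added force or noise. At infinite Prandtl number it also shows that no upright container with such plates has a larger exponent. In the solutions we construct, successive scales of height are served by different circulations, each costing a comparable drop in temperature. This recalls the logarithmic background profile in the upper bound of \citet{DOR}, and it is the same chain of scales that produces the logarithm in Lemma~\ref{L:weighted}.

Vertical partitions are known to enhance heat transport in experiments when gaps are left between them and the plates \citep{Bao}. By part (i), rigid insulating partitions without such gaps cannot raise the exponent above $\frac13$ at $\Pra=\infty$, however they are arranged. By part (ii), they can be arranged so that a steady flow reaches it.

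Three limitations should be kept in mind. First, we have made no effort on the power of the logarithm, which is enormous, so \eqref{lower} is a purely asymptotic statement. Second, we do not prove that the solutions are stable. Third, the posts are essential to the proof: their channels make each circulation turn around slowly, and this is what justifies \eqref{model}. Whether the exponent $\frac13$ is attained between no-slip plates in the layer without posts, and whether it can be exceeded there at finite Prandtl number, are questions this paper leaves open.

\end{document}
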